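\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}

\title[Heisenberg chains of higher rank]{The Plancherel theorem for Heisenberg chains of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The string hypothesis predicts which wave functions of the nested Bethe ansatz make up the spectrum of an integrable spin chain. We prove it for the infinite $SU(N)$ Heisenberg ferromagnet and for its deformation with real parameter $q>1$, for all $N$ and any finite number of particles. More precisely, we construct an explicit unitary operator which diagonalizes the Hamiltonian, prove asymptotic completeness, and compute the scattering operator. This extends the theorems of Babbitt--Thomas from $SU(2)$ to all ranks. A scaling limit gives the Plancherel theorem for the attractive delta-function gas on the line with arbitrary statistics.
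\end{abstract}

\maketitle

\section{Introduction}

\subsection{Heisenberg chains of higher rank}\label{chains}
Fix a real number $q\geq 1$ and put $[m]:=q^{m-1}+q^{m-3}+\cdots+q^{1-m}$. Let $\CC^N$ have orthonormal basis $|0\rangle,\dots,|N-1\rangle$. Define an operator $C$ on $\CC^N\otimes\CC^N$ by
\begin{equation}\label{C}
C|aa\rangle=[2]\,|aa\rangle,\qquad C|ab\rangle=|ba\rangle+q^{\operatorname{sgn}(b-a)}|ab\rangle\quad(a\neq b).
\end{equation}
The Hamiltonian $\sum_{y\in\ZZ}([2]-C_{y,y+1})$ acts on the Hilbert space spanned by the configurations with finitely many non-zero letters, called particles. For $q=1$, it is the $SU(N)$ Heisenberg ferromagnet \cite{S}. For $q>1$, it is the Perk--Schultz chain \cite{PS}, which is the XXZ chain when $N=2$. Its formal eigenfunctions are given by the nested Bethe ansatz of Yang and Sutherland \cite{Y}, \cite{S}. The problem is to select from them a complete orthonormal family.

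We work in the following generality. Let $n\geq 1$, and let $U$ be a finite-dimensional Hilbert space with self-adjoint operators $C_1,\dots,C_{n-1}$ satisfying the Hecke relations
\begin{equation}\label{hecke}
\begin{gathered}
C_j^2=[2]C_j,\qquad C_iC_j=C_jC_i\quad(|i-j|>1),\\
C_jC_{j+1}C_j-C_j=C_{j+1}C_jC_{j+1}-C_{j+1}.
\end{gathered}
\end{equation}
For $q=1$, this means that $U$ is a unitary representation of $\mathfrak{S}_n$ and $C_j=1+s_j$. Let $X_n:=\{x\in\ZZ^n\mid x_1<\cdots<x_n\}$. Define a bounded self-adjoint operator on $\ell^2(X_n;U)$ by
\[
(Hf)(x):=n[2]f(x)-\sum_{x\pm e_j\in X_n}f(x\pm e_j)-\sum_{j:\,x_{j+1}=x_j+1}C_jf(x).
\]
For $U=(\CC^{N-1})^{\otimes n}$ with the operators \eqref{C} on the non-zero letters, see \cite{J}, this is the $n$-particle sector of the chain above.

\subsection{The Bethe amplitudes}
Define
\[
r(z,z'):=\frac{z'-z}{1+zz'-[2]z},\qquad R_j(z,z'):=r(z,z')\,C_j-1.
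\]
For $z=(z_1,\dots,z_n)$ and $\sigma\in\mathfrak{S}_n$, write $z_\sigma:=(z_{\sigma(1)},\dots,z_{\sigma(n)})$. There are unique rational functions $A_\sigma(z)$ with values in $\operatorname{End}(U)$ such that $A_e=1$ and
\begin{equation}\label{cocycle}
A_{s_j}(z)=R_j(z_j,z_{j+1}),\qquad A_{\sigma\sigma'}(z)=A_{\sigma'}(z_\sigma)A_\sigma(z),
\end{equation}
see Subsection \ref{rmatrix}.

\subsection{Strings}\label{strings}
For $m\geq 1$, $0\leq j\leq m$, and $\xi\in\CC$, put
\[
D_j(\xi):=\frac{[m-j]\,\xi+[j]}{[m]}.
\]
The \emph{$m$-string} of $\xi$ is the sequence $(D_0/D_1,\dots,D_{m-1}/D_m)$. For $\xi=e^{\ii p}$ on the unit circle $\TT$, its wave function, energy, and velocity are
\begin{gather*}
b_m(\xi;y):=\xi^{y_1}\prod_{j=1}^{m-1}\big(1-|D_j(\xi)|^2\big)^{1/2}D_j(\xi)^{y_{j+1}-y_j-1}\qquad(y\in X_m),\\
\varepsilon_m(\xi):=\frac{q^m+q^{-m}-2\cos p}{[m]},\qquad \varepsilon_m'(\xi):=\frac{2\sin p}{[m]}.
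\end{gather*}
These are the usual bound states of the XXZ chain, see for example \cite{NSS}.

A composition $\m=(m_1,\dots,m_k)$ of $n$ cuts $\{1,\dots,n\}$ into consecutive blocks $B_1,\dots,B_k$. Let
\[
U_\m:=\{u\in U\mid C_ju=[2]u\text{ whenever }j,j+1\text{ lie in one block}\}.
\]
For $\xi=(\xi_1,\dots,\xi_k)$, let $z(\xi)$ be the concatenation of the $m_i$-strings of the $\xi_i$, and let $\varepsilon_\m(\xi):=\sum_i\varepsilon_{m_i}(\xi_i)$. A \emph{shuffle} is a permutation $\sigma$ such that $\sigma^{-1}$ increases on every block. For a shuffle $\sigma$ and $x\in X_n$, let $x^{\sigma,i}:=(x_{\sigma^{-1}(a)})_{a\in B_i}\in X_{m_i}$. For almost all $\xi\in\TT^k$, we obtain linear maps
\begin{equation}\label{Psi}
\Psi_\m(\xi;x):=\sum_{\sigma\text{ shuffle}}\ \prod_{i=1}^k b_{m_i}(\xi_i;x^{\sigma,i})\,A_\sigma(z(\xi)):\ U_\m\to U.
\end{equation}

\subsection{The Plancherel theorem}
Equip $\TT^k$ with the Haar probability measure $D\xi$. Let $\Omega^+_\m$, respectively $\Omega^-_\m$, be the subset of $\TT^k$ on which the sequence of velocities $\varepsilon'_{m_i}(\xi_i)$ is strictly increasing, respectively strictly decreasing.

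\begin{thm}\label{thm1}
Let $q\geq 1$ and let $U$ satisfy \eqref{hecke}. For either sign, the map defined on finitely supported functions by
\[
(\F_\pm f)_\m(\xi):=\sum_{x\in X_n}\Psi_\m(\xi;x)^*f(x)
\]
extends to a unitary operator
\[
\F_\pm:\ell^2(X_n;U)\xrightarrow{\sim}\bigoplus_{\m}L^2(\Omega^\pm_\m;U_\m),
\]
where $\m$ runs over the compositions of $n$. It transforms $H$ into multiplication by $\varepsilon_\m$. In particular, the spectrum of $H$ is absolutely continuous.
\end{thm}

For $N=2$ and $q=1$, this is the theorem of Babbitt--Thomas \cite{BT}. The XXZ chain was treated by Babbitt--Gutkin \cite{BG} and Gutkin \cite{G}, and by Borodin--Corwin--Petrov--Sasamoto \cite{BCPS} as part of a general theory in rank one.

In higher rank, Tracy--Widom \cite{TW3} and Borodin--Wheeler \cite{BW} expanded delta functions in Bethe functions by contour integrals. Their contours lie off the spectrum, so these expansions are not spectral resolutions of $H$. For finite chains, completeness in an algebraic sense was proved by Mukhin--Tarasov--Varchenko \cite{MTV} and by Chernyak--Leurent--Volin \cite{CLV}; these results do not locate the Bethe roots on strings. To our knowledge, Theorem \ref{thm1} is new for every $N\geq 3$.

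\subsection{The scattering operator}
For $u\in L^2(\Omega_\m^\pm;U_\m)$ and $\tau\in\RR$, the free motion of $k$ bound states is the following function on $X_n$:
\[
f_\tau(x):=\int_{\Omega^\pm_\m}e^{-\ii\tau\varepsilon_\m(\xi)}\prod_{i=1}^k b_{m_i}(\xi_i;x^{e,i})\,u(\xi)\,D\xi.
\]
Write $\m^{\op}$ and $\xi^{\op}$ for the reversed sequences. Let $\omega$ be the shuffle which reverses the order of the blocks, so that $z(\xi)_\omega=z(\xi^{\op})$.

\begin{thm}\label{thm2}
We have $\|e^{-\ii\tau H}\F_\pm^*u-f_\tau\|\to 0$ as $\tau\to\pm\infty$. Thus $\F^*_\pm$ are the wave operators, and they are asymptotically complete. The scattering operator is given by
\[
(\F_+\F_-^*u)_{\m^{\op}}(\xi^{\op})=A_\omega(z(\xi))\,u_\m(\xi).
\]
\end{thm}

By \eqref{cocycle}, the matrix $A_\omega$ is a product of $\binom{k}{2}$ exchanges of two strings. For $N=2$ and $q=1$, Theorem \ref{thm2} is also due to Babbitt--Thomas \cite{BT}.

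\subsection{The attractive gas}
Let $U$ be a unitary representation of $\mathfrak{S}_n$. The operator
\[
H^0:=-\sum_a\partial_a^2-2\sum_{a<b}\delta(x_a-x_b)
\]
is defined by its quadratic form on equivariant functions $\RR^n\to U$. We identify these with their restrictions to $X^0_n:=\{x_1<\cdots<x_n\}\subset\RR^n$. Any attractive coupling reduces to this one by scaling.

The $m$-string of $p\in\RR$ is $v_j:=\ii p/m+(m+1)/2-j$ for $1\leq j\leq m$. Define $\Psi^0_\m(p;x)$ by \eqref{cocycle} and \eqref{Psi}, using these strings and replacing $r$ and $b_m$ by
\[
r^0(v,v'):=\frac{v'-v}{v'-v-1},\qquad b^0_m(p;y):=(m-1)!\,e^{v_1y_1+\cdots+v_my_m}.
\]
Let $\Omega^0_\m:=\{p_1/m_1<\cdots<p_k/m_k\}\subset\RR^k$, with measure $\prod_i dp_i/2\pi$.

\begin{thm}\label{thm3}
The map $(\F_0f)_\m(p):=\int_{X_n^0}\Psi^0_\m(p;x)^*f(x)\,dx$ extends to a unitary operator from $L^2(X_n^0;U)$ onto $\bigoplus_\m L^2(\Omega^0_\m;U_\m)$. It transforms $H^0$ into multiplication by
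\[
\varepsilon^0_\m(p):=\sum_i\left(\frac{p_i^2}{m_i}-\frac{m_i^3-m_i}{12}\right).
\]
\end{thm}

These wave functions go back to McGuire \cite{M} and Yang \cite{Y}. For bosons, that is, for trivial $U$, their completeness was proved by Oxford \cite{O} and by Heckman--Opdam \cite{HO}.

\subsection{Plan of the paper}
Section \ref{s2} collects the algebraic properties of Bethe functions. In Section \ref{s3}, we write the identity operator as an integral of a matrix-valued symmetric Laurent polynomial against a scalar Cauchy determinant. A factorization of Fredholm determinants converts this integral into a sum over strings, and Theorem \ref{thm1} follows. Section \ref{s4} contains the proofs of Theorems \ref{thm2} and \ref{thm3}, followed by examples.

\section{Preliminaries}\label{s2}

\subsection{Notations}
We write $Dz:=dz/(2\pi\ii z)$, and use the same symbol for products of such forms. Circles are oriented counterclockwise. For $x\in\ZZ^n$, let $z^x:=\prod_a z_a^{x_a}$. Let $E_\m$ be the orthogonal projection of $U$ onto $U_\m$. For a rational function $F(\xi)$, put $F^\sharp(\xi):=F(1/\bar\xi)^*$. This is a rational function which equals $F^*$ on $\TT^k$.

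Let $g(z):=1/([2]-z)$. The denominator of $r(z,z')$ is
\begin{equation}\label{den}
1+z(z'-[2])=(z'-[2])(z-g(z')).
\end{equation}
For $q>1$, put $t:=q^{-2}$ and introduce the coordinate $w$ by $z=(qw+1)/(q+w)$. In this coordinate, $g$ is multiplication by $t$, and
\begin{equation}\label{w}
r(z,z')=\frac{w'-w}{q^{-1}w'-qw},\qquad Dz=J(w)\,Dw,\qquad J(w):=\frac{(q^2-1)w}{(qw+1)(q+w)}.
\end{equation}
If $w'/w=q^{2\theta}$, then $r=[\theta]/[\theta-1]$, where $[\theta]:=(q^\theta-q^{-\theta})/(q-q^{-1})$.

\subsection{The $R$-matrix}\label{rmatrix}
Checking on the two eigenspaces of $C_j$ gives
\begin{equation}\label{Rdef}
\begin{gathered}
(1+zz'-zC_j)R_j(z,z')=-(1+zz'-z'C_j),\\
R_j(z,z')^{-1}=R_j(z',z)=R_j(1/z,1/z').
\end{gathered}
\end{equation}
Write $r_{ab}:=r(z_a,z_b)$. By \eqref{hecke}, the Yang--Baxter equation
\[
R_j(z_2,z_3)R_{j+1}(z_1,z_3)R_j(z_1,z_2)=R_{j+1}(z_1,z_2)R_j(z_1,z_3)R_{j+1}(z_2,z_3)
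\]
follows from $r_{13}(1-r_{12}r_{23})=r_{12}+r_{23}-[2]r_{12}r_{23}$. For $q>1$, with $r_{12}=[\alpha]/[\alpha-1]$ and $r_{23}=[\beta]/[\beta-1]$, both sides equal $-[\alpha+\beta]/([\alpha-1][\beta-1])$. The case $q=1$ follows by continuity. So \eqref{cocycle} is consistent.

A reduced word for $\sigma$ expresses $A_\sigma$ as a product with one factor $R_j(z_a,z_b)$ for each pair $a<b$ such that $\sigma^{-1}(a)>\sigma^{-1}(b)$. We always expand $A_\sigma$ in this way.

\subsection{Bethe functions}
For $x,y\in\ZZ^n$, define
\[
\psi(z;x):=\sum_{\sigma\in\mathfrak{S}_n}A_\sigma(z)z_\sigma^x,\qquad
\psi^\vee(z;y):=\sum_{\sigma\in\mathfrak{S}_n}A_\sigma(z)^{-1}z_\sigma^{-y}.
\]
By \eqref{cocycle} and \eqref{Rdef},
\begin{equation}\label{cov}
\begin{gathered}
\psi(z_\sigma;x)A_\sigma(z)=\psi(z;x),\qquad \psi^\vee(z_\sigma;y)=A_\sigma(z)\psi^\vee(z;y),\\
\psi^\vee(z;y)=\psi(1/\bar z;y)^*.
\end{gathered}
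\end{equation}

\begin{prop}\label{bethe}
(a) On $X_n$, we have $H\psi(z;\cdot)=\sum_a([2]-z_a-z_a^{-1})\,\psi(z;\cdot)$.

(b) The function $\psi(z;x)\prod_{a<b}r_{ab}^{-1}$ is a Laurent polynomial in $z$, and
\[
P(z;x,y):=\psi(z;x)\psi^\vee(z;y)\prod_{a\neq b}r_{ab}^{-1}
\]
is a symmetric Laurent polynomial in $z$.
\end{prop}

\begin{proof}
(a) On $\ZZ^n$, the function $\psi$ satisfies the free difference equation with this eigenvalue. It remains to check that $\psi(x+e_j)+\psi(x-e_{j+1})=C_j\psi(x)$ when $x_{j+1}=x_j+1$. This follows from \eqref{Rdef} by pairing $\sigma$ with $\sigma s_j$.

(b) The only denominators in $\psi$ are monomials and those of the $r_{ab}$ with $a<b$, each of the latter occurring at most once. So it suffices to show that $\psi$ vanishes at a generic point of $z_a=z_b$. For $b=a+1$, this follows from \eqref{cov}, since $R_a(z,z)=-1$. The general case reduces to this one by \eqref{cov}. In the same way, $\psi^\vee\prod_{a<b}r_{ba}^{-1}$ is a Laurent polynomial. Symmetry of $P$ follows from \eqref{cov}.
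\end{proof}

\subsection{Bethe functions on strings}
The $D_j$ satisfy $D_{j-1}+D_{j+1}=[2]D_j$, with $D_0=\xi$ and $D_m=1$. So an $m$-string $(z_1,\dots,z_m)$ satisfies $z_{j+1}=g(z_j)$, and
\begin{gather}
z^y=\xi^{y_1}\prod_{j=1}^{m-1}D_j^{y_{j+1}-y_j},\qquad D_j^\sharp=D_{m-j}/\xi,\qquad z_j^\sharp=1/z_{m+1-j},\label{mono}\\
1-D_jD_j^\sharp=\frac{[j][m-j]}{[m]^2}\big(q^m+q^{-m}-\xi-\xi^{-1}\big).\label{norm}
\end{gather}
In particular, $|D_j|<1$ for $0<j<m$ and $\xi\in\TT\setminus\{1\}$. Moreover,
\[
\sum_j([2]-z_j-z_j^{-1})=[2]-z_m-z_1^{-1}=\varepsilon_m(\xi).
\]

Let $z=z(\xi)$ for a composition $\m$ and generic $\xi$. By \eqref{den}, every $r_{ab}$ with $a<b$ is regular at $z$, because no iterate of $g$ is the identity. If $a,a+1$ lie in one block, then
\begin{equation}\label{kill}
R_a(z_a,z_{a+1})=C_a/[2]-1,
\end{equation}
and this operator vanishes on $U_\m$. A permutation which is not a shuffle has a reduced word starting with such an $s_a$. So only the shuffles contribute to $\psi(z;x)E_\m$. By \eqref{mono},
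\begin{equation}\label{Psipsi}
\Psi_\m(\xi;x)=\prod_{i=1}^k\prod_{j=1}^{m_i-1}\frac{(1-|D_j(\xi_i)|^2)^{1/2}}{D_j(\xi_i)}\cdot\psi(z(\xi);x)\big|_{U_\m},
\end{equation}
where $D_j(\xi_i)$ is formed with $m=m_i$. Hence $H\Psi_\m=\varepsilon_\m\Psi_\m$. Define the rational functions
\begin{equation}\label{K}
\begin{gathered}
\nu_m:=\prod_{j=1}^{m-1}\Big(\frac{1}{D_jD_j^\sharp}-1\Big),\\
K_\m(\xi;x,y):=\prod_{i=1}^k\nu_{m_i}(\xi_i)\cdot\psi(z(\xi);x)\,E_\m\,\psi(z(\xi);y)^\sharp.
\end{gathered}
\end{equation}
Then $K_\m(\xi;x,y)=\Psi_\m(\xi;x)\Psi_\m(\xi;y)^*$ almost everywhere on $\TT^k$.

For $q>1$, let $w$ be the coordinate of the first entry of an $m$-string. Its entries have coordinates $w,tw,\dots,t^{m-1}w$. With $L_j:=w+q^{2j-1}$, we have
\begin{equation}\label{L}
z_j=q\frac{L_{j-1}}{L_j},\qquad D_j=q^{m-j}\frac{L_j}{L_m},\qquad \xi=q^m\frac{L_0}{L_m}.
\end{equation}
If $w=q^{m-1}\zeta$, then $\xi=(q^m\zeta+1)/(q^m+\zeta)$. So $w\mapsto\xi$ maps the circle $|w|=q^{m-1}$ onto $\TT$, preserving the orientation.

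\section{The resolution of the identity}\label{s3}

\subsection{Small contours}
Formulas of the following kind are due to Tracy--Widom \cite{TW1}, \cite{TW3}. We include a proof.

\begin{prop}\label{small}
For $x,y\in X_n$ and all sufficiently small $\rho>0$,
\[
\delta_{xy}\operatorname{id}_U=\frac{1}{n!}\oint_{|z_a|=\rho}P(z;x,y)\prod_{a\neq b}r_{ab}\,Dz.
\]
\end{prop}

\begin{proof}
By \eqref{cov}, the integrand is $\sum_\sigma\psi(z_\sigma;x)z_\sigma^{-y}$. So the right-hand side equals
\[
G:=\oint_{|z_a|=\rho}\psi(z;x)z^{-y}\,Dz.
\]
Fix $\rho'>[2]+1$ and assume that $\rho(\rho'+[2])<1$. We claim that $G$ is unchanged when all the radii are replaced by $\rho'$.

Move the contours in the order $z_n,\dots,z_1$. When $z_j$ moves, we have $|z_a|=\rho$ for $a<j$ and $|z_b|=\rho'$ for $b>j$. By \eqref{den}, the poles crossed are $z_j=g(z_b)$ for $b>j$, and they are simple for generic values of the other variables. Fix $b$. We show that the residue, as a function of $z_b$, has integral zero.

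First, it is holomorphic for $\rho'\leq|z_b|<\infty$. Indeed, write $\psi$ as a Laurent polynomial times $\prod_{a<c}r_{ac}$. Only two kinds of denominators can vanish in this region. The denominator of $r_{ab}$, for $a<j$, vanishes at $g(z_b)=z_a$, and it is cancelled by the numerator of $r_{aj}$. The denominator of $r_{jc}$, for $c>j$ and $c\neq b$, vanishes at $z_b=z_c$, and it is cancelled by the numerator $z_b-z_c$.

Second, the residue tends to zero as $z_b\to\infty$. To see this, expand $\psi$ as a sum over $\sigma$. A term contributes only if $\sigma^{-1}(b)<\sigma^{-1}(j)$. Since $z_j=g(z_b)\sim-1/z_b$, and $x$ and $y$ are strictly increasing,
\[
z_b^{\,x_{\sigma^{-1}(b)}-y_b}\,z_j^{\,x_{\sigma^{-1}(j)}-y_j}=O(z_b^{-2}).
\]
The residue of $r_{jb}\,dz_j/z_j$ is $O(z_b)$, and the other factors of $A_\sigma$ are bounded. So the term is $O(z_b^{-1})$. This proves the claim.

Each $A_\sigma$ is holomorphic for $|z_a|\leq\rho$. On the small circles, the term of $\sigma$ therefore vanishes unless $x_i\leq y_{\sigma(i)}$ for all $i$. By \eqref{Rdef}, each $A_\sigma$ is also holomorphic in the variables $1/z_a$ for $|z_a|\geq\rho'$. On the large circles, the term of $\sigma$ vanishes unless $x_i\geq y_{\sigma(i)}$ for all $i$. Thus $G=0$ unless $\sum x_i=\sum y_i$. In that case a non-zero term has $x_i=y_{\sigma(i)}$ for all $i$, so $\sigma=e$ and $x=y$. This term equals $\operatorname{id}_U$.
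\end{proof}

\subsection{From small contours to strings}
Let $q>1$. For a composition $\m$ and $w=(w_1,\dots,w_k)$, put
\begin{gather*}
w\circ\m:=(w_1,tw_1,\dots,t^{m_1-1}w_1,\ \dots,\ w_k,tw_k,\dots,t^{m_k-1}w_k),\\
\Delta_\m(w):=\det\left(\frac{w_i}{w_i-t^{m_j}w_j}\right)_{i,j=1}^k.
\end{gather*}
Cauchy's determinant formula gives
\[
\Delta_\m(w)=\prod_i\frac{1}{1-t^{m_i}}\prod_{i<j}\frac{(w_i-w_j)(t^{m_i}w_i-t^{m_j}w_j)}{(w_i-t^{m_j}w_j)(t^{m_i}w_i-w_j)}.
\]
For $m_i=m_j=1$, the last fraction is $r_{ij}r_{ji}$ by \eqref{w}. Products of these fractions telescope along strings. Hence
\begin{equation}\label{cauchy}
\Delta_\m(w)=\prod_i\frac{1}{1-t^{m_i}}\ {\prod_{a,b}}'\,r_{ab},
\end{equation}
where the primed product is over ordered pairs in different blocks, evaluated at $w\circ\m$.

Let $\gamma$ be the image of $|z|=\rho$ in the $w$-plane. It is a circle around $-1/q$. We take $\rho$ so small that the disc bounded by $\gamma$ lies in $t<|w|<1$.

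Residue expansions indexed by strings appear in \cite{HO}, \cite{BC}, \cite{BCPS}. The proof of the version below uses a factorization similar to one of Tracy--Widom \cite{TW2}.

\begin{prop}\label{collapse}
Let $P$ be a symmetric Laurent polynomial in $z_1,\dots,z_n$, and let $F(w_1,\dots,w_n):=P(z)\prod_a(1-t)J(w_a)$. Then
\[
\frac{1}{n!}\oint_{\gamma^n}\Delta_{(1,\dots,1)}(w)F(w)\,Dw=\sum_{\m}\frac{1}{k!}\oint_{|w_i|=1}\Delta_\m(w)F(w\circ\m)\,Dw,
\]
where $k$ is the length of $\m$.
\end{prop}

\begin{proof}
Symmetric tensors are spanned by $n$th powers. We may therefore assume that $F=\prod_af(w_a)$, where $f$ is rational, has poles only at $-q^{\pm1}$, and satisfies $f(0)=0$. Put $f_m(w):=f(w)f(tw)\cdots f(t^{m-1}w)$.

Let $\mathcal{A}$ be the Hardy space of the domain between $\gamma$ and $\TT$. Cauchy's formula gives $1=\Pi_++\Pi_-$ on $\mathcal{A}$, where
\[
(\Pi_+\phi)(w):=\oint_\TT\frac{w'\phi(w')}{w'-w}\,Dw',\qquad(\Pi_-\phi)(w):=-\oint_\gamma\frac{w'\phi(w')}{w'-w}\,Dw'.
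\]
Define $(T\phi)(w):=f(w)\phi(tw)$. The closed disc $|w|\leq t$ lies inside the domain, so $T$ is of trace class.

The operator $T^m\Pi_+$ is the restriction map $\mathcal{A}\to L^2(\TT)$ followed by a trace class operator $L^2(\TT)\to\mathcal{A}$. Composing these in the opposite order gives the integral operator on $\TT$ with smooth kernel
\begin{equation}\label{kernel}
f_m(w)\,\frac{w'}{w'-t^mw}
\end{equation}
with respect to $Dw'$. Likewise, $-T^m\Pi_-$ gives the operator with kernel \eqref{kernel} on $\gamma$. Traces and Fredholm determinants do not depend on the order of composition. In particular,
\[
\operatorname{tr}T^m=\left(\oint_\TT-\oint_\gamma\right)\frac{f_m(w)}{1-t^m}\,Dw=\frac{f(0)^m}{1-t^m}=0,
\]
so $\det(1-\lambda T)=1$. For small $\lambda$,
\[
1-\lambda T\Pi_-=(1-\lambda T)\Big(1+\sum_{m\geq1}\lambda^mT^m\Pi_+\Big).
\]
Therefore $\det(1-\lambda T\Pi_-)=\det(1+\sum_m\lambda^mT^m\Pi_+)$. Expand both sides in Fredholm series using \eqref{kernel}, and compare the coefficients of $\lambda^n$.
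\end{proof}

\subsection{The contribution of a string configuration}
We apply Proposition \ref{collapse} to the entries of $P(z;x,y)$, for $x,y\in X_n$. Let $\xi_i$ correspond to $w_i$ by \eqref{L}.

\begin{prop}\label{density}
Let $q>1$.

(a) We have the equality of rational differential forms
\[
\Delta_\m(w)F(w\circ\m)\,Dw=K_\m(\xi;x,y)\,D\xi.
\]
In particular, $K_\m$ is unchanged when the pairs $(m_i,\xi_i)$ are permuted.

(b) As a function of $w\in(\CC^*)^k$, $K_\m$ is regular away from the hypersurfaces $w_i=-q^{-1}$, $w_i=-q^{2m_i-1}$, and $w_i=t^{m_j}w_j$.
\end{prop}

\begin{proof}
(a) Let $\sigma_0$ reverse each block. Write $a\prec b$ if $a<b$ lie in the same block. By \eqref{cov},
\[
P(z;x,y)=\psi(z;x)\,M(z)\,\psi^\vee(z_{\sigma_0};y)\prod_{a\prec b}r_{ab}^{-1}\ {\prod_{a,b}}'\,r_{ab}^{-1},
\]
where $M(z):=A_{\sigma_0}(z)^{-1}\prod_{a\prec b}r_{ba}^{-1}$. We evaluate each factor at $z=z(\xi)$ for generic $\xi$. By \eqref{cov} and \eqref{mono}, $\psi^\vee(z_{\sigma_0};y)=\psi(z(\xi);y)^\sharp$.

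The evaluation of $M$ is the usual fusion of $R$-matrices, compare \cite{J}. The operator $M$ is a product of factors $C_j-r_{ba}^{-1}$, one for each pair $a\prec b$, with $j\prec j+1$. Here $r_{ba}^{-1}=[\theta-1]/[\theta]$ for $\theta=b-a$. Given $j\prec j+1$, choose a reduced word for $\sigma_0$ starting with $s_j$. Then the leftmost factor of $M$ is $C_j$. So the image of $M$ lies in $U_\m$. Since $E_\m C_j=[2]E_\m$ for these $j$,
\[
M=E_\m M=\prod_{a\prec b}\frac{[b-a+1]}{[b-a]}\,E_\m=\prod_i[m_i]!\,E_\m.
\]
Also $\prod_{a\prec b}r_{ab}^{-1}=\prod_i[m_i]!$. The primed product cancels against \eqref{cauchy}. So (a) reduces to an identity for one string:
\begin{equation}\label{one}
([m]!)^2\,\frac{(1-t)^m}{1-t^m}\prod_{j=0}^{m-1}J(t^jw)\,Dw=\nu_m(\xi)\,D\xi.
\end{equation}
From \eqref{w}, \eqref{mono}, and \eqref{L}, we get
\begin{gather*}
J(t^jw)=\frac{q^{2j}(q-q^{-1})w}{L_jL_{j+1}},\qquad D_jD_j^\sharp=\frac{L_jL_{m-j}}{L_0L_m},\\
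q^m+q^{-m}-\xi-\xi^{-1}=\frac{(q^{2m}-1)^2\,w}{q^{m+1}L_0L_m},\qquad D\xi=\frac{(q^{2m}-1)\,w}{qL_0L_m}\,Dw.
\end{gather*}
Together with \eqref{norm}, these show that both sides of \eqref{one} equal
\[
[m]\,([m-1]!)^2\,q^{m^2-m}(q-q^{-1})^{2m-1}\,\frac{w^m\,Dw}{L_0L_1^2\cdots L_{m-1}^2L_m}.
\]

(b) By (a), the only other possible poles are the hypersurfaces $L_j(w_i)=0$ with $0<j<m_i$. We examine them using \eqref{K}. Only shuffles contribute to $\psi(z(\xi);x)E_\m$. For a shuffle $\sigma$, formula \eqref{mono} shows that $z_\sigma^x$ is a Laurent polynomial in $\xi$ divisible by $\prod_i\prod_{0<j<m_i}D_j(\xi_i)$. This product and its $\sharp$-conjugate cancel the denominators of the $\nu_{m_i}$. The matrices $A_\sigma$ and $A_\sigma^\sharp$ depend only on the ratios of the $w_i$. So $K_\m$ is regular at a generic point of each of these hypersurfaces, and they are not poles.
\end{proof}

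\subsection{The isotropic limit}
The individual terms of \eqref{Psi} can be unbounded on $\TT^k$. We need the following estimate in order to let $q\to1$.

\begin{prop}\label{bound}
Let $U=(\CC^n)^{\otimes n}$ with the operators \eqref{C}. Let $1<q\leq2$ and $\eta:=\log q$.

(a) For fixed $x$ and $y$, $K_\m(\xi;x,y)$ is bounded on $\TT^k$, uniformly in $q$.

(b) Let $\kappa:=\eta^2$. If $p$, $\kappa x$, and $\kappa y$ stay in bounded sets as $q\to1$, then $K_\m(e^{\ii\kappa p};x,y)=O(\kappa^{n-k})$.
\end{prop}

\begin{proof}
(a) Fix $\xi\in\TT^k$, so that $|w_h|=q^{m_h-1}$ for $1\leq h\leq k$. Replace each $w_h$ by $q^{hs}w_h$. By Proposition \ref{density}, $K_\m$ is holomorphic in $s$ for $|s|\leq1/(2n)$. By the maximum principle, it suffices to bound it on one circle around $s=0$ in this disc.

By \eqref{K}, $K_\m$ is a fixed polynomial in $E_\m$, the $C_j$, the $z_a^{\pm1}$, and the $r_{ab}$ with $a,b$ in different blocks. By \eqref{w} and \eqref{L}, each of these scalars has the form
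\[
q^{\pm1}\,\frac{1-q^{\mp2}\alpha q^{cs}}{1-\alpha q^{cs}},
\]
where $\alpha\neq0$ is independent of $s$, and $c$ is an integer with $0<|c|\leq n$.

Each denominator has at most one zero in $|s|\leq1/n$, and the number of denominators is bounded in terms of $n$. So there is a circle, with centre $0$ and radius between $1/(4n)$ and $1/(2n)$, whose distance from all their zeros is at least a positive constant depending only on $n$. On this circle, $|1-\alpha q^{cs}|\geq c_n\eta$ for some $c_n>0$. Since $1-q^{\mp2}=O(\eta)$, all the scalars above are bounded there, uniformly in $\xi$ and $q$.

(b) For $\xi=e^{\ii\kappa p}$, formula \eqref{L} gives
\begin{equation}\label{scaling}
w=q^{m-1}\frac{q^m\xi-1}{q^m-\xi}=q^{\,m-1+2\ii p/m+o(1)}.
\end{equation}
So, on the circle chosen above, all entries of $w\circ\m$ are $1+O(\eta)$. Since $z-1=(q-1)(w-1)/(q+w)$, we get $z_a=1+O(\kappa)$. Thus the monomials with exponents $x$ and $y$ are bounded, and $\nu_m=O(\kappa^{m-1})$. The $r_{ab}$ are bounded as in (a).
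\end{proof}

\begin{prop}\label{resolution}
For all $q\geq1$, all $U$, all $x,y\in X_n$, and either sign,
\[
\delta_{xy}\operatorname{id}_U=\sum_\m\int_{\Omega_\m^\pm}\Psi_\m(\xi;x)\Psi_\m(\xi;y)^*\,D\xi.
\]
\end{prop}

\begin{proof}
Let $q>1$. By Propositions \ref{small}, \ref{collapse}, \ref{density}, and by \eqref{cauchy},
\[
\delta_{xy}\operatorname{id}_U=\sum_\m\frac{1}{k!}\oint_{|w_i|=1}K_\m(\xi;x,y)\,D\xi.
\]
Deform the contour through the tori $|w_i|=q^{s(m_i-1)}$, for $0\leq s\leq1$. These tori avoid the hypersurfaces of Proposition \ref{density}(b), because $-1<s(m_i-1)<2m_i-1$ and $s(m_j-m_i)<2m_j$. At $s=1$, the contour is $\xi\in\TT^k$. Two velocities coincide only on a null set. By the symmetry of $K_\m$, we may thus order the pairs $(m_i,\xi_i)$ by velocity and drop the factor $1/k!$. This proves the formula for $q>1$.

For $U=(\CC^n)^{\otimes n}$, let $q\to1$. The integrands and the indicator functions of $\Omega^\pm_\m$ converge almost everywhere. Proposition \ref{bound}(a) and dominated convergence give the formula for $q=1$ and this $U$. Both sides are images of elements of $\CC[\mathfrak{S}_n]$ which do not depend on $U$, and $\CC[\mathfrak{S}_n]$ acts faithfully on $(\CC^n)^{\otimes n}$. So the formula holds for every $U$.
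\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{proof1}
By Proposition \ref{resolution}, $\F_\pm$ is an isometry. Since $H\Psi_\m=\varepsilon_\m\Psi_\m$, it intertwines $H$ with multiplication by $\varepsilon_\m$. It remains to prove that it is surjective.

Call $u:\Omega^\pm_\m\to U_\m$ a \emph{test function} if it is smooth, with compact support avoiding the sets $\xi_i=1$ and the poles of the $A_\sigma(z(\xi))$. Test functions are dense in $L^2(\Omega^\pm_\m;U_\m)$. Since $\F_\pm\F_\pm^*$ is the orthogonal projection onto the image of $\F_\pm$, it suffices to show that $\|\F^*_\pm u\|=\|u\|$ for every test function.

Let $Y:=X_{m_1}\times\cdots\times X_{m_k}$. Define $\mathcal{J}:L^2(\TT^k;U)\to\ell^2(Y;U)$ by
\[
(\mathcal{J}\chi)(y^1,\dots,y^k):=\int\prod_ib_{m_i}(\xi_i;y^i)\,\chi(\xi)\,D\xi.
\]
Use as coordinates on $Y$ the first entries $a_i:=y^i_1$ and the gaps $y^i_{j+1}-y^i_j$. For $\xi\neq1$, the sum of $|b_m(\xi;y)|^2$ over the gaps is $1$. So $\mathcal{J}$ is an isometry, by Parseval's formula in the variables $a_i$.

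Each shuffle $\sigma$ defines an injection $X_n\to Y$, $x\mapsto x^\sigma:=(x^{\sigma,i})_i$. These injections have disjoint images. Let $Y^+$ be the image for $\sigma=e$. Put $u_\tau:=e^{-\ii\tau\varepsilon_\m}u$. Then
\begin{equation}\label{packets}
(e^{-\ii\tau H}\F_\pm^*u)(x)=(\F_\pm^*u_\tau)(x)=\sum_{\sigma\text{ shuffle}}\mathcal{J}(A_\sigma u_\tau)(x^\sigma).
\end{equation}

We claim that the norm of $\mathcal{J}(A_\sigma u_\tau)$ on $Y\setminus Y^+$ tends to zero as $\tau\to\pm\infty$. For fixed gaps, its $\ell^2$-norm in $a\in\ZZ^k$ does not depend on $\tau$. By dominated convergence, it is enough to prove the claim for fixed gaps. Outside $Y^+$, some difference $a_{i+1}-a_i$ is then bounded above by a constant. On the support of $u$, we have $\tau(\varepsilon'_{m_{i+1}}-\varepsilon'_{m_i})\geq c|\tau|$ for some $c>0$. So, for large $|\tau|$, the gradient of the phase $a\cdot p-\tau\varepsilon_\m(e^{\ii p})$ has norm at least $c'(|a|+|\tau|)$, with $c'>0$. Repeated integration by parts bounds the integral by any negative power of $|a|+|\tau|$. The claim follows.

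The claim shows that the terms of \eqref{packets} with $\sigma\neq e$ tend to zero in $\ell^2$. The remaining term is $f_\tau$, the restriction of $\mathcal{J}u_\tau$ to $Y^+$. Hence
\begin{equation}\label{asymp}
\|e^{-\ii\tau H}\F^*_\pm u-f_\tau\|\to0,\qquad\|f_\tau\|\to\|u\|\qquad(\tau\to\pm\infty).
\end{equation}
Since $e^{-\ii\tau H}$ is unitary, $\|\F_\pm^*u\|=\|u\|$.

Finally, $\varepsilon_\m$ is real analytic and non-constant, so multiplication by $\varepsilon_\m$ has absolutely continuous spectrum. \qed

\section{Scattering and the continuum limit}\label{s4}

\subsection{Proof of Theorem \ref{thm2}}
For test functions, the first statement is \eqref{asymp}. It extends to all $u$ because the maps $u\mapsto f_\tau$ are contractions. Asymptotic completeness is the surjectivity of $\F_\pm^*$.

Let $z=z(\xi)$. Suppose that $j,j+1$ lie in one block of $\m^{\op}$, and let $a:=\omega(j)$. Then $\omega s_j=s_a\omega$, so \eqref{cocycle} gives
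\[
R_j(z_a,z_{a+1})A_\omega(z)=A_\omega(z_{s_a})R_a(z_a,z_{a+1}).
\]
By \eqref{kill}, it follows that $A_\omega(z)$ maps $U_\m$ to $U_{\m^{\op}}$. Now \eqref{cov} and \eqref{Psipsi} give
\[
\Psi_\m(\xi;x)=\Psi_{\m^{\op}}(\xi^{\op};x)\,A_\omega(z(\xi)).
\]
Reversal maps $\Omega^-_\m$ onto $\Omega^+_{\m^{\op}}$. For a test function $u$, we obtain $\F_-^*u=\F_+^*u'$, where $u'(\xi^{\op})=A_\omega(z(\xi))u(\xi)$. The formula for $\F_+\F_-^*$ follows by density. \qed

\subsection{Proof of Theorem \ref{thm3}}
We first show that $\F_0$ is an isometry. The construction is compatible with direct sums in $U$, and every irreducible representation of $\mathfrak{S}_n$ occurs in $(\CC^n)^{\otimes n}$. So we may take $U=(\CC^n)^{\otimes n}$ and use the family of Proposition \ref{bound}.

Let $f$ be smooth with compact support in $X_n^0$. Put $f_\kappa(x):=\kappa^{n/2}f(\kappa x)$ for $x\in X_n$, where $\kappa=(\log q)^2$. By Theorem \ref{thm1},
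\begin{equation}\label{lattice}
\|f_\kappa\|^2=\sum_\m\int\kappa^k\,\big\|(\F_+f_\kappa)_\m(e^{\ii\kappa p})\big\|^2\prod_i\frac{dp_i}{2\pi},
\end{equation}
where the integral is over $|p_i|<\pi/\kappa$ with $e^{\ii\kappa p}\in\Omega^+_\m$. As $q\to1$, the left-hand side tends to $\|f\|^2$. The indicator function of the domain of integration tends almost everywhere to that of $\Omega^0_\m$.

Fix $p\in\Omega^0_\m$, and let $v$ be the concatenation of its strings. By \eqref{scaling}, the entries of $w\circ\m$ are $q^{2v_a+o(1)}$. Hence $z_a=1+\kappa v_a+o(\kappa)$, and $r(z_a,z_b)\to r^0(v_a,v_b)$ for $a,b$ in different blocks. By \eqref{norm}, $1-|D_j|^2\sim j(m-j)\kappa$. Therefore
\[
\kappa^{(k-n)/2}\,\Psi_\m(e^{\ii\kappa p};x)-\Psi^0_\m(p;\kappa x)\to0,
\]
uniformly for bounded $\kappa x$. Here we regard both maps as operators on $U$ by composing with the projections $E_\m$, which depend continuously on $q$. Passing from Riemann sums to integrals, we see that the integrand of \eqref{lattice} tends to $\|(\F_0f)_\m(p)\|^2$. By Proposition \ref{bound}(b), it is uniformly bounded on bounded sets of $p$.

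No mass escapes to large $p$. Indeed, for small $\kappa$, the operator $H-n([2]-2)$ acts on $f_\kappa$ as minus the discrete Laplacian, so the norm of the result is $O(\kappa^2)$. On the other hand,
\[
\varepsilon_m(e^{\ii\kappa p})-m([2]-2)=\frac{2-2\cos\kappa p}{[m]}+O(\kappa^2),
\]
with an error term independent of $p$. So the region $|p|\geq M$ contributes $O(M^{-4})$ to \eqref{lattice}, uniformly in $\kappa$. Thus $\|\F_0f\|=\|f\|$.

Now let $U$ be arbitrary, and let $u:\Omega_\m^0\to U_\m$ be smooth with compact support. The function $\phi:=\F_0^*u$ is smooth on the closure of $X_n^0$ and decays rapidly with all its derivatives. Pairing $\sigma$ with $\sigma s_j$, as in Proposition \ref{bethe}, shows that
\[
C_j(\partial_{j+1}-\partial_j)\phi=-2\phi\qquad\text{on }x_j=x_{j+1};
\]
here \eqref{kill} again allows us to include the permutations which are not shuffles. This condition says that the equivariant extension of $\phi$ is continuous and that its normal derivatives have the jumps required by the delta potentials. By Green's formula, $\phi$ lies in the domain of $H^0$, and $H^0\phi=\F_0^*(\varepsilon^0_\m u)$.

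Since $\varepsilon^0_\m$ is bounded on the support of $u$, the exponential series gives
\[
e^{-\ii\tau H^0}\phi=\F_0^*(e^{-\ii\tau\varepsilon^0_\m}u).
\]
The integral of $|b_m^0|^2$ over the gaps is $1$, and the velocities $2p_i/m_i$ increase on $\Omega^0_\m$. So the argument of Subsection \ref{proof1}, with integrals in place of sums over positions, gives $\|\F_0^*u\|=\|u\|$. Hence $\F_0$ is unitary. The functions $u$ above span a core for multiplication by $\varepsilon^0_\m$, so this operator equals $\F_0H^0\F_0^*$. \qed

\subsection{Examples}

\subsubsection{}
Let $n=2$ and $q=1$. We check Proposition \ref{resolution} for $x=y=(0,1)$. On the sign representation there are no $2$-strings, and the formula reads $\frac12\int_{\TT^2}|z_2-z_1|^2\,Dz=1$. On the trivial representation, fix the total momentum $p$ and put $c:=\cos(p/2)$. The $2$-string contributes $1-|D_1|^2=1-c^2$. The pairs of $1$-strings contribute
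\[
\frac12\int_0^{2\pi}\frac{4c^2\sin^2\theta}{1+c^2-2c\cos\theta}\,\frac{d\theta}{2\pi}=c^2.
\]

\subsubsection{}
For the chain of Subsection \ref{chains}, $U_\m$ is a tensor product of $q$-symmetric powers of $\CC^{N-1}$. So a bound state of $m$ particles has $\binom{m+N-2}{m}$ internal states.

For $q=1$ and $U=(\CC^2)^{\otimes n}\otimes\operatorname{sgn}$, the operator $H$ is the supersymmetric $t$--$J$ model with $n$ electrons. Here $U_\m=\bigotimes_i\Lambda^{m_i}\CC^2$. So every state is asymptotically a superposition of configurations of single electrons and singlet pairs.

\subsubsection{}
For $q=1$ and $U=\CC[\mathfrak{S}_n]$, the operator $-H$ generates the motion of $n$ labelled particles in the interchange process on $\ZZ$. We have $\dim U_\m=n!/(m_1!\cdots m_k!)$, and the transition probabilities are the entries of
\[
e^{-\tau H}(x,y)=\sum_\m\int_{\Omega_\m^+}e^{-\tau\varepsilon_\m(\xi)}\,\Psi_\m(\xi;x)\Psi_\m(\xi;y)^*\,D\xi.
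\]

For $q>1$, consider the multi-species asymmetric exclusion process in which neighbouring letters $a\neq b$, read from left to right, are exchanged at rate $q^{\operatorname{sgn}(a-b)}$. Its generator is $-\mu^{-1}H\mu$. Here $\mu$ is multiplication by $q^{x_1+\cdots+x_n-\operatorname{inv}}$, and $\operatorname{inv}$ counts the inversions in the word of non-zero letters. So Theorem \ref{thm1} diagonalizes this generator on $\ell^2$ of the reversible measure $\mu^2$.

\begin{thebibliography}{BCPS}

\bibitem[BG]{BG} D. Babbitt and E. Gutkin, \emph{The Plancherel formula for the infinite XXZ Heisenberg spin chain}, Lett. Math. Phys. 20 (1990).

\bibitem[BT]{BT} D. Babbitt and L. Thomas, \emph{Ground state representation of the infinite one-dimensional Heisenberg ferromagnet. II. An explicit Plancherel formula}, Comm. Math. Phys. 54 (1977); \emph{III. Scattering theory}, J. Math. Phys. 19 (1978).

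\bibitem[BC]{BC} A. Borodin and I. Corwin, \emph{Macdonald processes}, Probab. Theory Related Fields 158 (2014).

\bibitem[BCPS]{BCPS} A. Borodin, I. Corwin, L. Petrov, and T. Sasamoto, \emph{Spectral theory for interacting particle systems solvable by coordinate Bethe ansatz}, Comm. Math. Phys. 339 (2015).

\bibitem[BW]{BW} A. Borodin and M. Wheeler, \emph{Colored stochastic vertex models and their spectral theory}, Ast\'erisque 437 (2022).

\bibitem[CLV]{CLV} D. Chernyak, S. Leurent, and D. Volin, \emph{Completeness of Wronskian Bethe equations for rational $\mathfrak{gl}_{m|n}$ spin chains}, Comm. Math. Phys. 391 (2022).

\bibitem[G]{G} E. Gutkin, \emph{Heisenberg--Ising spin chain: Plancherel decomposition and Chebyshev polynomials}, in: Calogero--Moser--Sutherland models, Springer, 2000.

\bibitem[HO]{HO} G. Heckman and E. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. 145 (1997).

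\bibitem[J]{J} M. Jimbo, \emph{A $q$-analogue of $U(\mathfrak{gl}(N+1))$, Hecke algebra, and the Yang--Baxter equation}, Lett. Math. Phys. 11 (1986).

\bibitem[M]{M} J. McGuire, \emph{Study of exactly soluble one-dimensional $N$-body problems}, J. Math. Phys. 5 (1964).

\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov, and A. Varchenko, \emph{Spaces of quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$}, Transform. Groups 19 (2014).

\bibitem[NSS]{NSS} B. Nachtergaele, W. Spitzer, and S. Starr, \emph{Droplet excitations for the spin-$1/2$ XXZ chain with kink boundary conditions}, Ann. Henri Poincar\'e 8 (2007).

\bibitem[O]{O} S. Oxford, \emph{The Hamiltonian of the quantized nonlinear Schr\"odinger equation}, Ph.D. thesis, UCLA, 1979.

\bibitem[PS]{PS} J. Perk and C. Schultz, \emph{New families of commuting transfer matrices in $q$-state vertex models}, Phys. Lett. A 84 (1981).

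\bibitem[S]{S} B. Sutherland, \emph{Model for a multicomponent quantum system}, Phys. Rev. B 12 (1975).

\bibitem[TW1]{TW1} C. Tracy and H. Widom, \emph{Integral formulas for the asymmetric simple exclusion process}, Comm. Math. Phys. 279 (2008); erratum, 304 (2011).

\bibitem[TW2]{TW2} C. Tracy and H. Widom, \emph{Asymptotics in ASEP with step initial condition}, Comm. Math. Phys. 290 (2009).

\bibitem[TW3]{TW3} C. Tracy and H. Widom, \emph{On the asymmetric simple exclusion process with multiple species}, J. Stat. Phys. 150 (2013).

\bibitem[Y]{Y} C. N. Yang, \emph{Some exact results for the many-body problem in one dimension with repulsive delta-function interaction}, Phys. Rev. Lett. 19 (1967); \emph{$S$ matrix for the one-dimensional $N$-body problem with repulsive or attractive $\delta$-function interaction}, Phys. Rev. 168 (1968).

\end{thebibliography}

\end{document}
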